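\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumitem,parskip}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate,1]{label={$(\roman*)$},leftmargin=*}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ad}{Ad}
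\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\len}{len}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}

\title{Ribet's Lemma for reductive groups over Noetherian rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ribet's Lemma, Fitting ideals, Selmer groups, pseudocharacters, good filtrations}

\begin{document}

\begin{abstract}
Let $\rho$ be an irreducible representation, valued in a split reductive group $G$ with simply connected derived group, whose pseudocharacter is congruent modulo an ideal $I$ to that of a representation $\sigma$ valued in a parabolic subgroup $P$. Assuming that the bad primes of $G$ are invertible, we prove that the Jacobian determinants that govern the cohomology of $\sigma$ in $\fg/\fp$ vanish modulo $I$. The coefficient ring is only assumed to be Noetherian, and there is no hypothesis on the residual representation.

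As applications, we extend the residually indistinguishable Ribet's Lemma of Dasgupta, Kakde, Silliman and Wang from $\GL_2$ to $\GL_n$, at every prime, and we prove a Ribet's Lemma for Selmer groups of $G$-valued representations. We also show that the na\"ive form of the Fitting ideal bound fails for $\GL_3$.
\end{abstract}

\maketitle

\section{Introduction}

Ribet's proof \cite{Rib} of the converse to Herbrand's theorem turns a congruence between modular forms into an extension of Galois characters. The algebraic step is now called \emph{Ribet's Lemma}: an irreducible two-dimensional representation over a complete discretely valued field, with residual characters $\chi$ and $\psi$, has a stable lattice whose reduction is a non-split extension of $\psi$ by $\chi$.

To bound Selmer groups, one needs to know how many extensions a congruence produces. The valuation ring is replaced by a Hecke algebra $T$, the congruence holds modulo an ideal $I\subset T$, and one wants a module of extensions whose Fitting ideal lies in $I$. Statements of this kind underlie \cite{MW,Wil,Urb,SU}, and Bella\"iche and Chenevier \cite{BC} developed a general theory for them. These arguments use idempotents to separate the residual constituents, which must therefore be distinct.

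Much less is known when constituents repeat. Over a discrete valuation ring, Bella\"iche \cite{Bel} and Ophir--Weiss \cite{OW2} construct non-split extensions over the residue field in every dimension, and \cite{OW1} treats higher congruences for $\GL_2$. Dasgupta, Kakde, Silliman and Wang \cite{DKSW} proved the Fitting ideal bound for $\GL_2$, which allowed them to complete the proof of the Brumer--Stark conjecture. In their introduction, they raise the problem of going beyond $\GL_2$. For groups other than $\GL_n$, even the multiplicity-free theory is at an early stage: see \cite{Urb} for $\GSp_4$, and \cite{Sud} for residual extensions in $\GSp_{2n}$.

In this paper, we prove a form of Ribet's Lemma for reductive groups that needs no residual hypothesis and no regularity assumption on $T$ (Theorem \ref{thm:jacobian}). We deduce Fitting ideal bounds with local conditions, both for $\GL_n$ (Theorem \ref{thm:gln}) and for general $G$ (Theorem \ref{thm:reductive}).

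Throughout, $T$ is a Noetherian commutative ring, $I$ is a proper ideal, $S=T/I$, and $K$ is any commutative ring containing $T$. We fix a split reductive group $G$ over $\Z$, with simply connected derived group and Lie algebra $\fg$. Parabolic and Levi subgroups over $\Z$ contain a fixed split maximal torus, and $G$ acts on $G^r$ and $\fg^r$ by conjugation.

\subsection{Jacobian determinants}

The following definition expresses a congruence of pseudocharacters in the sense of Lafforgue \cite{Laf}. For $\GL_n$, it is the usual congruence of characteristic polynomials.

\begin{defn}
Tuples $\rho\in G^r(K)$ and $\sigma\in G^r(S)$ are \emph{congruent} if, for every $f\in\cO(G^r)^G$, the value $f(\rho)$ lies in $T$ and reduces to $f(\sigma)$. Homomorphisms $\Gamma\to G(K)$ and $\Gamma\to G(S)$ are congruent if their values on every finite tuple in $\Gamma$ are congruent.
\end{defn}

Let $P\subset G$ be a proper parabolic subgroup with Lie algebra $\fp$, let $m\ge1$, and let $F\colon G_T^{m+1}\to\fg_T^m$ be an equivariant morphism. We think of $F$ as $m$ relations between $m+1$ generators. Since $P$ and $\fp$ are the attracting loci of a cocharacter, $F$ maps $P^{m+1}$ into $\fp^m$. Hence, at a point $\sigma\in P^{m+1}(S)$, the derivative of $F$ in the last $m$ variables induces an endomorphism
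\[\partial F(\sigma)\colon(\fg/\fp)^m\otimes S\to(\fg/\fp)^m\otimes S.\]
Here, tangent spaces of $G$ are identified with $\fg$ by right translation.

\begin{thm}\label{thm:jacobian}
Assume that the bad primes of $G$ are invertible in $T$. Let $\rho\in G^{m+1}(K)$ and $\sigma\in P^{m+1}(S)$ be congruent, with $F(\rho)=0$ and $F(\sigma)=0$. Suppose that $\rho$ is not conjugate into $P^{m+1}$ at any geometric point of $\Spec K$. Then
\[\det\partial F(\sigma)=0\quad\text{in }T/I.\]
When $G=\GL_n$, the same holds with $\Mat_n^{m+1}$ and $\fp^{m+1}$ in place of $G^{m+1}$ and $P^{m+1}$.
\end{thm}

The group $\GL_n$ has no bad primes, and a bad prime is always at most $5$. When $F$ comes from a presentation of a group, $\partial F(\sigma)$ is a matrix of Fox derivatives. Its kernel consists of the $\fg/\fp$-valued cocycles that vanish on the first generator. For knot groups, the theorem is thus an integral and scheme-theoretic relative of the vanishing of twisted Alexander polynomials at deformable reducible representations \cite{HP}.

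Our strategy comes from \cite{DKSW}: we show that the determinant is the value at $\sigma$ of an invariant function that vanishes at $\rho$, and we find this function by mapping a Koszul complex to a complex of acyclic modules. The construction in \cite{DKSW} uses explicit identities between $2\times2$ matrices. We instead obtain a canonical class from duality, and take a truncated bar complex as the target.

\subsection{Ribet's Lemma for $\GL_n$}

For the rest of the introduction, assume that $T$ is local, with residue field $\F$. In higher rank, one congruence is shared between several modules of extensions. We formulate the resulting bound as follows.

\begin{defn}\label{def:large}
Let $(N_\alpha)$ be a finite family of finitely generated $S$-modules, whose index set is partitioned into \emph{types}. The family is \emph{large} if there are polynomials $d_\alpha$ over $S$, in finitely many variables, such that
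\begin{enumerate}
\item the coefficients of $d_\alpha$ generate the zeroth Fitting ideal $\Fitt_S(N_\alpha)$;
\item polynomials of different types have no variable in common;
\item $\prod_\alpha d_\alpha=0$.
\end{enumerate}
\end{defn}

By Lemma \ref{lem:gauss}, a large family satisfies
\begin{equation}\label{eq:fitting}
\prod_\alpha\Fitt_T(N_\alpha)\subset I
\end{equation}
as soon as at most one $\Fitt_S(N_\alpha)$ of each type is non-principal. In particular, \eqref{eq:fitting} holds if the types are distinct, or if the modules have square presentations. Example \ref{ex:counter} shows that \eqref{eq:fitting} can fail otherwise, already for $\GL_3$.

Let $R$ be a finitely generated associative $T$-algebra. Let $\rho\colon R\to\Mat_n(K)$ and $\sigma_i\colon R\to\Mat_{n_i}(S)$, for $1\le i\le k$, be $T$-algebra homomorphisms. Assume that each $\sigma_i$ is residually absolutely irreducible and that, for all $a\in R$,
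\begin{equation}\label{eq:charpoly}
\det(t-\rho(a))\in T[t],\qquad \det(t-\rho(a))\equiv\prod_{i=1}^k\det(t-\sigma_i(a))\pmod I.
\end{equation}
The reductions $\overline\sigma_i$ may coincide. Put $W_{ij}=\Hom_S(\sigma_j,\sigma_i)$, an $R$-bimodule. For an $S$-module $M$ and $z\in W_{ij}\otimes M$, write $\delta z$ for the inner derivation $a\mapsto z\sigma_j(a)-\sigma_i(a)z$.

\begin{defn}
Let $(R_v)_{v\in\Sigma}$ be a finite non-empty family of finitely generated subalgebras of $R$, and fix $v_0\in\Sigma$. Let $\Sel_{ij}(M)$ be the module of pairs $(\kappa,(z_v)_{v\in\Sigma})$, where $\kappa\colon R\to W_{ij}\otimes M$ is a $T$-linear derivation, $z_v\in W_{ij}\otimes M$, $\kappa|_{R_v}=\delta z_v$ and $z_{v_0}=0$. Let $N_{ij}$ be the finitely generated $S$-module that represents $\Sel_{ij}$.
\end{defn}

\begin{thm}\label{thm:gln}
Let $\{1,\dots,k\}=A\sqcup B$, with $A$ and $B$ non-empty. Assume one of the following.
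\begin{enumerate}
\item The representation $\rho$ is absolutely irreducible over every residue field of $K$, the set $\Sigma$ is $\{v_0\}$, and $R_{v_0}=T[\gamma]$ for some $\gamma\in R$.
\item The representation $\rho$ is irreducible over every residue field of $K$, and $B=\{k\}$ with $n_k=1$. Each $R_v$ stabilises a rank one direct summand of $K^n$, and acts on it by a character $\xi_v\colon R_v\to T$ with $\xi_v\equiv\sigma_k|_{R_v}\pmod I$.
\end{enumerate}
Then $(N_{ij})_{i\in A,\,j\in B}$ is large, where the type of $(i,j)$ is the pair of isomorphism classes $(\overline\sigma_i,\overline\sigma_j)$.
\end{thm}

In applications, $R$ is a quotient of the group algebra of a Galois group, the $R_v$ come from decomposition groups, and $g\mapsto\kappa(g)\sigma_j(g)^{-1}$ is a cocycle. For $n=2$, case $(ii)$ recovers \cite[Thm.~2.1]{DKSW} when, in their notation, $\widetilde{\mathbf T}=\mathbf T$ and the auxiliary set of places $\mathcal P$ is empty.

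\subsection{Selmer groups for reductive groups}

Now assume that $T$ is complete and that $\F$ is finite, of characteristic $p$. We call $p$ \emph{admissible} if it is good for $G$ and there is an equivariant morphism $\ell\colon G\to\fg$ over $\Z_{(p)}$ with $\ell(1)=0$ and $d\ell_1=\mathrm{id}$. For $\GL_n$, every prime is admissible: take $\ell(g)=g-1$. Projecting $g-1$ to $\fg$ in a suitable representation shows that every odd prime is admissible for $\GSp_{2n}$ and $\GSpin_n$, and every good prime for the exceptional groups.

Let $L\subset G$ be a Levi subgroup with maximal central torus $Z$, and let $P$ be any proper parabolic subgroup containing $L$. Write $\fg_\alpha$ for the weight spaces of $Z$ on $\fg\otimes S$, and $\Phi$ for the set of weights that occur in $\fg/\fp$. These representations of $L$ are the ones that appear in constant terms of Eisenstein series. For example, up to twist, they include $\Sym^2$ of $\GL_2$ when $G=\GSp_4$, and $\Sym^3$ when $G=G_2$.

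Let $\Gamma$ be a topologically finitely generated profinite group. Let $\rho\colon\Gamma\to G(K)$ and $\sigma\colon\Gamma\to L(S)$ be continuous and congruent. Continuity of $\rho$ means that, for each $f\in\cO(G)$, the function $f\circ\rho$ is a continuous map into a finitely generated $T$-submodule of $K$.

\begin{defn}\label{def:greenberg}
A \emph{Greenberg condition} consists of a closed subgroup $\Gamma_v\subset\Gamma$, an element $\gamma_v\in\Gamma_v$, a parabolic subgroup $Q_v\subset G$, a $G(K)$-conjugate $Q_v^\rho$ of $Q_v$, and a $G(S)$-conjugate $Q_v^\sigma$ with Lie algebra $\fq_v$, such that:
\begin{enumerate}
\item $Q_v^\rho$ contains $\rho(\Gamma_v)$, and $Q_v^\sigma$ contains $\sigma(\Gamma_v)$ and $Z$;
\item the images of $\rho(\gamma_v)$ and $\sigma(\gamma_v)$ in the Levi quotient of $Q_v$ are congruent;
\item $1-\Ad\sigma(\gamma_v)$ is invertible on $(\fg\otimes S)/\fq_v$.
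\end{enumerate}
\end{defn}

Fix a set of Greenberg conditions, possibly empty, and any $\gamma\in\Gamma$. For a finitely generated $S$-module $M$, let $\Sel_\alpha(M)$ be the module of continuous cocycles $\kappa\colon\Gamma\to\fg_\alpha\otimes M$ with $\kappa(\gamma)=0$, whose class vanishes in
\[H^1\big(\Gamma_v,(\fg_\alpha/(\fg_\alpha\cap\fq_v))\otimes M\big)\]
for every $v$. If $1-\Ad\sigma(\gamma)$ is invertible on $\fg_\alpha$, this is the usual Selmer group. In general, it maps to the usual Selmer group with kernel $(\fg_\alpha\otimes M)^{\gamma}/(\fg_\alpha\otimes M)^\Gamma$.

\begin{thm}\label{thm:reductive}
Assume that $p$ is admissible, that $\rho$ is not conjugate into $P$ at any geometric point of $\Spec K$, and that $\fg_\alpha\otimes\F$ is an absolutely irreducible $\Gamma$-module for each $\alpha\in\Phi$. Then $\Sel_\alpha$ is represented by a finitely generated $S$-module $N_\alpha$, and $(N_\alpha)_{\alpha\in\Phi}$ is large, where the type of $\alpha$ is the isomorphism class of $\fg_\alpha\otimes\F$.
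\end{thm}

The modules $\fg_\alpha\otimes\F$ may be isomorphic to one another, and may be trivial. When $L$ is a torus, their irreducibility is automatic.

\subsection{The graph of extensions}

Bella\"iche \cite{Bel} proved that the directed graph of extensions between the residual constituents of an irreducible representation is connected, and Ophir--Weiss \cite{OW2} bounded distances in this graph using maximal lattices. Theorem \ref{thm:gln} has the following weighted consequence, in which repeated constituents are separate vertices.

\begin{cor}\label{cor:graph}
Let $T$ be a complete discrete valuation ring with uniformiser $\pi$ and fraction field $K$, and let $I=(\pi^h)$. Let $\rho\colon\Gamma\to\GL_n(T)$ be a representation of a group that is absolutely irreducible over $K$. Suppose that \eqref{eq:charpoly} holds on $\Gamma$ for residually absolutely irreducible $\sigma_i\colon\Gamma\to\GL_{n_i}(S)$. Let $R$ be the image of $T[\Gamma]$ under $\rho\times\prod_i\sigma_i$. Then, for every partition $\{1,\dots,k\}=A\sqcup B$ into non-empty sets,
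\[\sum_{i\in A,\,j\in B}\len\Ext^1_{R/\pi^hR}(\sigma_j,\sigma_i)\ge h.\]
\end{cor}

\section{Preliminaries}

Let $\Lambda$ be a localisation of $\Z$ in which the bad primes of $G$ are invertible, and assume that $T$ is a $\Lambda$-algebra. Unless a subscript indicates otherwise, schemes are over $\Lambda$.

\subsection{Good filtrations}

\begin{defn}
A $G$-module over $\Lambda$ is \emph{good} if it is a directed union of finite free submodules, each of which has a good filtration over every algebraically closed $\Lambda$-field.
\end{defn}

We use the following standard results.

\begin{prop}\label{prop:good}\leavevmode
\begin{enumerate}
\item If $C$ is good, then $H^i(G,C\otimes T)=0$ for $i>0$, and $(C\otimes T)^G=C^G\otimes T$.
\item Tensor products of good modules, and their restrictions to Levi subgroups, are good.
\item The modules $\cO(G)$ and $\cO(\fg)$ are good.
\item The ring $\cO(\Mat_n^r)^{\GL_n}$ is generated by the coefficients of the characteristic polynomials of words in the $r$ matrices.
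\end{enumerate}
\end{prop}

Part $(i)$ follows from \cite[II.4.13 and Chapter B]{Jan} and the universal coefficient theorem. Part $(ii)$ is due to Donkin and Mathieu \cite[II.4.21, II.4.24]{Jan}. For $(iii)$, see \cite[II.4.20, II.4.22, B.8]{Jan}. The assertion about $\cO(\fg)$, due to Andersen and Jantzen, reduces to the simply connected case, since $G$ acts trivially on $\fg/\Lie G^{\mathrm{der}}$. Part $(iv)$ is Donkin's theorem \cite{Don}. It implies that \eqref{eq:charpoly} need only be checked on words in a set of generators of $R$.

\subsection{Elements with a stable flag}

Let $H=G$ and $H_P=P$, or, when $G=\GL_n$, let $H=\Mat_n$ and $H_P=\fp$. Let $A_P$ be the ring of class functions on the Levi quotient of $H_P$, so that $A_G=\cO(H)^G$. Consider the Grothendieck--Springer morphism
\[q\colon\widetilde H=G\times^PH_P\to H.\]
It is proper, and elements of $A_P$ define invariant functions on $\widetilde H$. The next result is familiar in characteristic zero. We include a proof because we need it integrally.

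\begin{prop}\label{prop:springer}
The ring $A_P$ is finite free over $A_G$. Moreover, $H^i(\widetilde H,\cO)=0$ for $i>0$, and
\[H^0(\widetilde H,\cO)=\cO(H)\otimes_{A_G}A_P.\]
In particular, $H^0(\widetilde H,\cO)$ is good.
\end{prop}

\begin{proof}
Freeness is the Pittie--Steinberg theorem \cite{St75} for $H=G$, and a classical property of symmetric polynomials for $H=\Mat_n$. It remains to show that the map of perfect complexes $\cO_H\otimes_{A_G}A_P\to Rq_*\cO$ is an isomorphism. This can be checked over each algebraically closed field. There, $\Mat_n$ is covered by the translates of $\GL_n$ by scalar matrices, so we may assume that $H=G$.

Put $\cP=G/P$. The scheme $\widetilde G$ is the preimage of the diagonal under the smooth morphism $G\times\cP\to\cP\times\cP$ given by $(g,x)\mapsto(x,gx)$. Hence, the derived fibre of $Rq_*\cO$ at $g$ is
\[R\Gamma\big(\cP\times\cP,\ \cO_{\mathrm{diag}}\otimes^{\mathbf L}\cO_{\mathrm{graph}(g)}\big).\]
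Suppose that $g$ is semisimple. The fixed scheme $\cP^g$ is smooth, and is a disjoint union of flag varieties of the connected centraliser of $g$. The diagonal and the graph meet along $\cP^g$, with excess conormal bundle $(\Omega^1_{\cP}|_{\cP^g})^g=\Omega^1_{\cP^g}$. Thus, their $i$-th Tor sheaf is $\Omega^i_{\cP^g}$. On a flag variety, in any characteristic, $H^j(\Omega^i)=0$ for $i\ne j$ (see \cite[II.6.18]{Jan} and \cite{Tot}). It follows that the derived fibre at $g$ is concentrated in degree $0$.

The set of $g$ at which the derived fibre is not concentrated in degree $0$ is closed and stable under conjugation. The closure of every conjugacy class contains a semisimple element, so this set is empty. Therefore, $R^iq_*\cO=0$ for $i>0$.

By \cite[Thms.~6.11 and 8.1]{St65}, the fibres of $G\to\Spec A_G$ are irreducible complete intersections that are smooth in codimension one. (Steinberg treats $G^{\mathrm{der}}$, and the fibres for $G$ are central translates of his.) So this morphism is flat with normal integral fibres, and $G'=G\times_{\Spec A_G}\Spec A_P$ is normal and integral. Since $G^{\mathrm{der}}$ is simply connected, the Weyl group acts freely on the regular elements of a maximal torus. Hence, the proper morphism $\widetilde G\to G'$ is an isomorphism over the regular semisimple locus. By Zariski's main theorem, $H^0(\widetilde G,\cO)=\cO(G')$.
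\end{proof}

\subsection{Matrices with a common eigenline}

Let $G=\GL(V)$, with $V=\Lambda^n$. Let $X_e$ be the scheme of tuples $(y_1,\dots,y_e,\xi_1,\dots,\xi_e,l)$, where the $y_a$ are matrices, the $\xi_a$ are scalars, and $l\subset V$ is a line killed by every $y_a-\xi_a$. It is smooth over $\Lambda$ and proper over $Y_e=\Mat_n^e\times\mathbb A^e$.

\begin{lem}\label{lem:lines}
We have $H^i(X_e,\cO)=0$ for $i>0$. The map $\cO(Y_e)\to H^0(X_e,\cO)$ is surjective, and both its kernel and its image are good.
\end{lem}

\begin{proof}
After replacing $y_a$ by $y_a-\xi_a$, we can discard the factor $\mathbb A^e$. Let $\cQ=V/l$ be the universal quotient on $\mathbb P^{n-1}$, and put $V'=(V^\vee)^{\oplus e}$. We must study the map
\[\Sym(V\otimes V')\to R\Gamma(\mathbb P^{n-1},\Sym(\cQ\otimes V')).\]
By \cite[Thm.~III.1.4]{ABW}, $\Sym^d(\cQ\otimes V')$ has a filtration, natural in $\cQ$ and $V'$, whose graded pieces are the products of Schur functors $\mathbb S_\lambda\cQ\otimes\mathbb S_\lambda V'$ with $|\lambda|=d$. If $\lambda$ has fewer than $n$ rows, then $R\Gamma(\mathbb S_\lambda\cQ)=\mathbb S_\lambda V$ by Kempf's vanishing theorem. Otherwise, $\mathbb S_\lambda\cQ=0$. This proves the vanishing and the surjectivity. It also shows that the kernel and image are filtered, in each degree, by modules $\mathbb S_\lambda V\otimes\mathbb S_\lambda V'$. These are good by Proposition \ref{prop:good}$(ii)$.
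\end{proof}

\subsection{Large families of modules}

In this subsection, $S$ is local with residue field $\F$.

\begin{lem}\label{lem:gauss}
If $(N_\alpha)$ is large and at most one $\Fitt_S(N_\alpha)$ of each type is non-principal, then $\prod_\alpha\Fitt_S(N_\alpha)=0$.
\end{lem}

\begin{proof}
If $\Fitt_S(N_\alpha)$ is principal, then it is generated by one coefficient $a_\alpha$ of $d_\alpha$. So we can write $d_\alpha=a_\alpha d'_\alpha$, where some coefficient of $d'_\alpha$ is $1$. By McCoy's theorem, $d'_\alpha$ is not a zero divisor, and we may cancel it from $\prod_\alpha d_\alpha=0$. The remaining polynomials involve disjoint sets of variables, so the coefficients of their product are all the products of their coefficients.
\end{proof}

Let $\cA$ be an $S$-algebra. Let $(W_\alpha)$ be finitely many non-zero $\cA$-modules, finite free over $S$, such that each map $\cA\to\End_S(W_\alpha)$ is surjective. Define the type of $\alpha$ to be the isomorphism class of $W_\alpha\otimes\F$. Let $\cR$ be a submodule of $\bigoplus_\alpha\Hom_S(W_\alpha^m,W_\alpha)$, on which $\cA$ acts through the targets. Let $N_\alpha$ be the quotient of $(W_\alpha^m)^\vee$ by the span of the forms $\phi\circ E$, for $\phi\in W_\alpha^\vee$ and $E\in\cR$. Thus,
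\[\Hom_S(N_\alpha,M)=\{u\in W_\alpha^m\otimes M: Eu=0\text{ for all }E\in\cR\}.\]

\begin{lem}\label{lem:criterion}
Suppose that, for every polynomial ring $S'$ over $S$ and all $E_1,\dots,E_m\in\cR\otimes S'$, the endomorphism $(E_1,\dots,E_m)$ of $\bigoplus_\alpha W_\alpha^m\otimes S'$ has determinant zero. Then $(N_\alpha)$ is large.
\end{lem}

\begin{proof}
The only maximal two-sided ideal of $\cA$ that contains the annihilator of $W_\alpha$ is the annihilator of $W_\alpha\otimes\F$. Hence, modules of different types have comaximal annihilators. By the Chinese remainder theorem, $\cR$ has $S$-module generators $r_1,\dots,r_c$, each supported on a single type. Put $E_i=\sum_bt_{ib}r_b$, with the $t_{ib}$ indeterminates, and let $d_\alpha$ be the determinant of $(E_1,\dots,E_m)$ on $W_\alpha^m$. Conditions $(ii)$ and $(iii)$ of Definition \ref{def:large} hold.

By multilinearity, the coefficients of $d_\alpha$ lie in $\Fitt_S(N_\alpha)$. Conversely, let $w$ be the rank of $W_\alpha$. Since $\cA$ surjects onto $\End_S(W_\alpha)$, any $w$ forms of the shape $\phi\circ E$ are the coordinates of the $\alpha$-component of one element of $\cR$. So the determinant of any $mw$ such forms is a value of $d_\alpha$ at an $S$-point. These determinants generate $\Fitt_S(N_\alpha)$.
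\end{proof}

\section{Jacobian determinants}

\subsection{Existence of an invariant lift}

Consider the following data.
\begin{itemize}[leftmargin=*]
\item A proper equivariant morphism $q\colon X\to Y$, with $X$ smooth over $\Lambda$ and $Y$ affine of finite type, such that $H^i(X,\cO)=0$ for $i>0$ and $C=H^0(X,\cO)$ is good.
\item An equivariant morphism $X\to G/P$. We write $\cT$ for the pullback of the tangent bundle, which is a quotient of $\fg\otimes\cO_X$, and put $\cE=\cT^{\oplus m}$.
\item A smooth $G$-stable closed subscheme $X^+\subset X$, whose normal bundle $\cN$ has an equivariant filtration with $m\ge1$ graded pieces, each isomorphic to $\cT|_{X^+}$.
\item An equivariant morphism $F\colon Y_T\to\fg_T^m$, such that the induced section $s$ of $\cE$ on $X_T$ vanishes on $X_T^+$.
\end{itemize}

The filtration gives an equivariant isomorphism $\det\cN\simeq\det\cE|_{X^+}$. Therefore, the determinant of $ds\colon\cN\to\cE|_{X^+}$ is a function on $X_T^+$. Let $X_F\subset X_T$ be the zero scheme of $F\circ q$.

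\begin{thm}\label{thm:lift}
There exists $\Delta\in C^G\otimes T$ with the following properties.
\begin{enumerate}
\item On the scheme $X_F\cap X_T^+$, we have $\Delta=\det ds$.
\item On the scheme $X_F\setminus X_T^+$, we have $\Delta=0$.
\item If $y\in Y_T(K)$ satisfies $F(y)=0$, and its image does not meet $q(X_T^+)$, then $\Delta$ maps to zero in $C\otimes_{\cO(Y),y}K$.
\end{enumerate}
\end{thm}

\begin{proof}
We work over $T$, and drop the subscript from $X$, $X^+$ and $Y$. All complexes are bounded, and lie in the derived category of quasi-coherent sheaves on the stack $[X/G]$.

\emph{Step 1: duality.} Let $c$ be the rank of $\cE$, and let $\Kos(s)=[\wedge^c\cE^\vee\to\cdots\to\cE^\vee\to\cO_X]$ be the Koszul complex, in degrees $-c,\dots,0$. We do not assume that $s$ is regular. Since $s$ vanishes on $X^+$, there is a map of perfect complexes $\Kos(s)\to\cO_{X^+}$. The immersion $X^+\subset X$ is regular of codimension $c$. By the fundamental local isomorphism and the self-duality of the Koszul complex, the dual map is
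\[\det\cN[-c]\to\Kos(s)\otimes\det\cE[-c].\]
These identifications are canonical, and hence equivariant. Twisting by $(\det\cE)^{-1}[c]$, we obtain a map $\cO_{X^+}\to\Kos(s)$. Its composite with $\cO_X\to\cO_{X^+}$ is a class
\[\theta\in\mathbb H^0([X/G],\Kos(s)),\]
whose restriction to $X\setminus X^+$ is zero.

We compute the image of $\theta$ in the cohomology sheaf $\cO_X/(s)$ near a point of $X^+$. Trivialise $\cE$, choose a regular sequence $b=(b_1,\dots,b_c)$ that defines $X^+$, and write $s=Db$ for a matrix $D$. The map $\Kos(s)\to\cO_{X^+}$ is represented by the map $\Kos(s)\to\Kos(b)$ given by the exterior powers of the transpose of $D$. On top cohomology, its dual is
\[\cO_X/(b)\to\cO_X/(s),\qquad 1\mapsto\det D.\]
Since $D|_{X^+}$ is the matrix of $ds$, the image of $\theta$ in $\cO_{X^+}$ is $\det ds$, up to a sign that we absorb into $\theta$.

\emph{Step 2: the bar complex.} Let $U=(\fg^m)^\vee$, so that $\cO(\fg^m)=\Sym U$, and let $d$ be the rank of $U$. Let $\Kos(F)$ be the Koszul complex of $F^*\colon U\to\cO_X$. The map $\cE^\vee\to U\otimes\cO_X$ induces a map $\Kos(s)\to\Kos(F)$.

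Let $\cB$ be the complex with $\cO_X\otimes(\Sym U)^{\otimes i}$ in degree $-i$, for $0\le i\le d$, and with differential
\[a[b_1|\cdots|b_i]\mapsto aF^*(b_1)[b_2|\cdots|b_i]+\sum_{j=1}^{i-1}(-1)^ja[b_1|\cdots|b_jb_{j+1}|\cdots|b_i]+(-1)^iab_i(0)[b_1|\cdots|b_{i-1}].\]
Its zeroth cohomology sheaf is $\cO_{X_F}$. The formula
\[a\otimes u_1\wedge\cdots\wedge u_i\mapsto\sum_{\tau\in\mathfrak S_i}\operatorname{sgn}(\tau)\,a[u_{\tau(1)}|\cdots|u_{\tau(i)}]\]
defines an equivariant map of complexes $\Kos(F)\to\cB$. Indeed, the first terms of the differential give the Koszul differential, the middle terms cancel in pairs, and the last terms vanish because $u(0)=0$ for $u\in U$. Let $\theta'\in\mathbb H^0([X/G],\cB)$ be the image of $\theta$.

\emph{Step 3: lifting.} Since $C$ is flat over $\Lambda$, base change gives $R\Gamma(X,\cO)=C\otimes T$. Thus,
\[H^j\big([X/G],\cO_X\otimes(\Sym U)^{\otimes i}\big)=H^j\big(G,C\otimes(\Sym U)^{\otimes i}\otimes T\big),\]
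which vanishes for $j>0$ by Proposition \ref{prop:good}. So $\cB$ is a bounded complex of acyclic sheaves in non-positive degrees, and the map
\[C^G\otimes T=H^0([X/G],\cO)\to\mathbb H^0([X/G],\cB)\]
is surjective. Let $\Delta$ be a preimage of $\theta'$. Then $\Delta$ and $\theta$ have the same image in $\cO_{X_F}$, so $(i)$ and $(ii)$ follow from Step 1.

For $(iii)$, let $Y'\subset Y$ be an affine open subscheme disjoint from the closed set $q(X^+)$, and let $X'=q^{-1}(Y')$. Since $R^jq_*\cO=0$ for $j>0$, we have
\[\mathbb H^0(X',\cB)=\big((C\otimes T)\otimes_{\cO(Y)}\cO(Y')\big)/(F).\]
The image of $\Delta$ in this ring is the restriction of $\theta'$, which is zero. The preimages of such $Y'$ cover $\Spec K$, and $(iii)$ follows.
\end{proof}

\begin{remark}
The local computation in Step 1 is classical, and goes back to Wiebe \cite{Wie}. In general, an invariant function on $X_F$ need not lift to an invariant function on $X_T$. Steps 2 and 3 show that it does if it comes from the derived zero locus. Good filtrations play a similar role in the study of excursion algebras in \cite{Zhu} and \cite[Ch.~VIII]{FS}.
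\end{remark}

\subsection{Vanishing of the Jacobian}

\begin{proof}[Proof of Theorem $\ref{thm:jacobian}$]
With $H$ and $H_P$ as in Proposition \ref{prop:springer}, put
\[Y=H^{m+1},\qquad X=\widetilde H\times H^m=G\times^P(H_P\times H^m),\qquad X^+=G\times^PH_P^{m+1}.\]
The normal bundle of $H_P$ in $H$ is $P$-equivariantly trivial with fibre $\fg/\fp$, so $\cN\simeq\cE|_{X^+}$. Since $F$ maps $H_P^{m+1}$ into $\fp^m$, the section $s$ vanishes on $X_T^+$. Let $(e_a)$ be a basis of $A_P$ over $A_G$. By Proposition \ref{prop:springer}, $\cO_X$ has no higher cohomology, and $C=\bigoplus_a\cO(Y)e_a$ is good. Theorem \ref{thm:lift} therefore provides a function
\[\Delta=\sum_ac_ae_a,\qquad c_a\in\cO(Y)^G\otimes T.\]

By hypothesis, $\rho$ does not meet $q(X_T^+)$. So Theorem \ref{thm:lift}$(iii)$ gives $c_a(\rho)=0$ in $K$ for every $a$. Since $\rho$ and $\sigma$ are congruent, $c_a(\rho)$ is an element of $T\subset K$ that reduces to $c_a(\sigma)$. Thus, $c_a(\sigma)=0$. Finally, $[1,\sigma]$ is an $S$-point of $X_F\cap X_T^+$, at which $ds=\partial F(\sigma)$. By Theorem \ref{thm:lift}$(i)$,
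\[\det\partial F(\sigma)=\sum_ac_a(\sigma)e_a([1,\sigma])=0.\qedhere\]
\end{proof}

\section{Applications}

The hypotheses of Theorems \ref{thm:jacobian} and \ref{thm:gln} on irreducibility, congruences and stable lines are preserved when we adjoin finitely many indeterminates to $T$, $S$ and $K$. We use this each time we apply Lemma \ref{lem:criterion}.

\subsection{On the theorem of Dasgupta, Kakde, Silliman and Wang}

\begin{proof}[Proof of Theorem $\ref{thm:gln}$]
Take $G=\GL_n$ and $\Lambda=\Z$. Let $\sigma=\bigoplus_i\sigma_i$, and let $P$ be the stabiliser of the coordinate subspace underlying $\bigoplus_{j\in B}\sigma_j$. Then $(\fg/\fp)\otimes S$ is identified with the space of block matrices $W=\bigoplus_{i\in A,\,j\in B}W_{ij}$.

Choose generators $x_1,\dots,x_r$ of $R$, with $r\ge1$, and generators $y_{v,1},\dots,y_{v,e}$ of each $R_v$. In case $(i)$, take $e=1$ and $y_{v_0,1}=\gamma$. Let $\widetilde R$ be the free $T$-algebra on all of these symbols, let $J=\ker(\widetilde R\to R)$, and put $m=r+|\Sigma|-1$. An element
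\[u=(u_1,\dots,u_r,(z_v)_{v\ne v_0})\in W^m\otimes M\]
determines a derivation $\kappa_u$ of $\widetilde R$, by $\kappa_u(x_b)=u_b$ and $\kappa_u(y_{v,a})=\delta z_v(y_{v,a})$, where $z_{v_0}=0$. For $f\in J$, put $E_f(u)=\kappa_u(f)$. The maps $E_f$ respect the decomposition of $W$, and $\Sel_{ij}(M)$ is their common kernel on $W_{ij}^m\otimes M$.

Since $\sigma(f)=0$, we have $\kappa_u(afb)=\sigma(a)\kappa_u(f)\sigma(b)$. Hence, the $E_f$ form a module $\cR$ over $\cA=R\otimes_TR^{\mathrm{op}}\otimes_TS$. By Burnside's theorem and Nakayama's lemma, $\cA$ surjects onto each $\End_S(W_{ij})$. By Lemma \ref{lem:criterion}, it suffices to show, after adjoining indeterminates, that
\begin{equation}\label{eq:det}
\det\big((E_{f_1},\dots,E_{f_m})\colon W^m\to W^m\big)=0\qquad\text{for all }f_1,\dots,f_m\in J.
\end{equation}
Evaluating $f_1,\dots,f_m$ on matrices defines an equivariant morphism $F$, which vanishes on the tuples given by $\rho$ and $\sigma$. In case $(i)$, the map in \eqref{eq:det} is $\partial F(\sigma)$, and Theorem \ref{thm:jacobian} applies.

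In case $(ii)$, use the notation of Lemma \ref{lem:lines}, and put
\[X=\Mat_n^r\times\prod_{v\in\Sigma}X_e,\qquad Y=\Mat_n^r\times\prod_{v\in\Sigma}Y_e.\]
A point of $X$ includes lines $(l_v)_{v\in\Sigma}$, and $l_{v_0}$ defines a map $X\to G/P=\mathbb P^{n-1}$. Let $X^+$ be the locus where all the $l_v$ are equal and are stable under $x_1,\dots,x_r$. The first condition is the preimage of the diagonal under the smooth map $X\to(\mathbb P^{n-1})^\Sigma$, and has normal bundle $\cT^{\oplus(|\Sigma|-1)}$. Inside this preimage, the second condition defines a vector subbundle, with normal bundle $\cT^{\oplus r}$. On $X^+$, every matrix stabilises $l_{v_0}$, so $s$ vanishes there.

By Lemma \ref{lem:lines} and the K\"unneth formula, Theorem \ref{thm:lift} applies, and $\cO(Y)\to C$ is surjective with a kernel that has a finite filtration by good modules. Thus, $\Delta$ lifts to $\cO(Y)^G\otimes T$. By Proposition \ref{prop:good}$(iv)$, it is a polynomial over $T$ in the eigenvalues $\xi_{v,a}$ and in the coefficients of characteristic polynomials of words.

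The representation $\rho$, with its stable lines, defines a $K$-point of $X_F$. By irreducibility, this point does not meet $X_T^+$, so $\Delta$ vanishes on it. The representation $\sigma$, with every $l_v$ equal to the line of $\sigma_k$, defines an $S$-point of $X_F\cap X_T^+$. By \eqref{eq:charpoly} and the congruences $\xi_v\equiv\sigma_k$, the function $\Delta$ vanishes on this point too. So $\det ds=0$ there.

It remains to identify $ds$. To $u\in W^m$, attach the tangent vector that adds $\varepsilon u_b$ to $\sigma(x_b)$, and moves the $v$-th factor $X_e$ by the action of $1+\varepsilon z_v$. These vectors map isomorphically onto the normal space of $X^+$. Along such a vector, $l_{v_0}$ is fixed and $f\in J$ takes the value $\varepsilon\kappa_u(f)$. Therefore, $ds$ is the map in \eqref{eq:det}.
\end{proof}

\begin{remark}
The proof of \eqref{eq:det} does not use the residual irreducibility of the $\sigma_i$. The assumption $n_k=1$ in case $(ii)$ enters through Lemma \ref{lem:lines}, and we do not know whether it can be removed. Closely related vanishing statements fail for general flag varieties \cite{VX}.
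\end{remark}

The next example shows that the conclusion of Theorem \ref{thm:gln} cannot be replaced by \eqref{eq:fitting}.

\begin{exmp}\label{ex:counter}
Let $\F$ be any field, let $T=\F[[a_2,a_3,b_2,b_3,c]]$, with maximal ideal $\fm$ and fraction field $K$, and let
\[I=(c,\ a_2a_3,\ b_2b_3,\ a_2b_3+a_3b_2)+\fm^3,\qquad R=T\langle\gamma,a,b,x\rangle/(a\gamma,\ b\gamma,\ ax\gamma,\ bx\gamma).\]
Define $\rho$ by
\[\gamma\mapsto\operatorname{diag}(1,0,0),\quad a\mapsto\operatorname{diag}(0,0,a_2+a_3),\quad b\mapsto\operatorname{diag}(0,0,b_2+b_3),\quad x\mapsto\begin{pmatrix}0&0&c\\1&0&0\\0&1&0\end{pmatrix}.\]
It is absolutely irreducible, since $\rho(\gamma)$ and $\rho(x)$ generate $\Mat_3(K)$. Let $\sigma_1$ send $(\gamma,a,b,x)$ to $(1,0,0,0)$, and, for $i=2,3$, let $\sigma_i$ send it to $(0,a_i,b_i,0)$. Modulo $I$, the image under $\rho$ of a non-empty word $w$ is triangular with diagonal $(\sigma_1(w),0,\sigma_2(w)+\sigma_3(w))$, and $\sigma_2(w)\sigma_3(w)=0$. So \eqref{eq:charpoly} holds.

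Take $A=\{2,3\}$, $B=\{1\}$ and $R_{v_0}=T[\gamma]$. For a derivation into $W_{i1}\otimes M$ with $\kappa(\gamma)=0$, the four relations read $\kappa(a)=\kappa(b)=0$ and $a_i\kappa(x)=b_i\kappa(x)=0$. Thus, $N_{i1}=S/(a_i,b_i)$. The product of the two Fitting ideals contains $a_2b_3$, which is not in $I$. On the other hand, $(a_2t_1+b_2t_2)(a_3t_1+b_3t_2)=0$ in $S[t_1,t_2]$, so the family is large.
\end{exmp}

\subsection{Greenberg conditions and Selmer groups}

In this subsection, $p$ is admissible, $\Lambda=\Z_{(p)}$ and $H=G$. We first show that a Greenberg condition can be written as an equivariant equation. For a parabolic subgroup $Q$ with Lie algebra $\fq$, let $d_Q\in A_Q$ be the function $g\mapsto\det(1-\Ad g\mid\fg/\fq)$.

\begin{lem}\label{lem:local}
Let $\xi\colon A_Q\to T$ be a homomorphism with $\xi(d_Q)\in T^\times$. There is an equivariant morphism $\Psi\colon G_T^2\to\fg_T$ with the following property. Let $S'$ be a $T$-algebra, let $g\in Q(S')$ satisfy $f(g)=\xi(f)$ for all $f\in A_Q$, and let $y\in G(S')$ lie in $Q$ modulo a square-zero ideal. Then $\Psi(g,y)=0$ if and only if $y\in Q(S')$.
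\end{lem}

\begin{proof}
Write $Q=L_QU$ for the Levi decomposition, and let $U^-$ be the opposite unipotent radical. The big cell $U^-Q$ is the non-vanishing locus of the function $c$ that sends $y$ to the determinant of the $\Lie U$-block of $\Ad y$. This function is invariant under conjugation by $L_Q$. For sufficiently large $j$, the formula
\[\mu(ux)=c(ux)^j\ell(u),\qquad u\in U^-,\ x\in Q,\]
therefore extends to an $L_Q$-equivariant morphism $\mu\colon G\to\fg$. Since $d\ell_1=\mathrm{id}$, a point $y$ as in the statement satisfies $\mu(y)=0$ if and only if $y\in Q(S')$.

Let $Q^\circ$ and $L_Q^\circ$ be the loci where $d_Q$ is invertible. For $l\in L_Q^\circ$, the map $1-\Ad l$ is also invertible on $\Lie U$. Filtering $U$ by vector groups shows that $(u,l)\mapsto ulu^{-1}$ is an isomorphism $U\times L_Q^\circ\to Q^\circ$. Hence,
\[(ulu^{-1},y)\mapsto d_Q(l)^{j'}\Ad(u)\mu(u^{-1}yu)\]
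is a $Q$-equivariant morphism $Q^\circ\times G\to\fg$. For sufficiently large $j'$, it extends to $Q\times G$, and so defines a $G$-equivariant morphism $(G\times^QQ)\times G\to\fg$. By Proposition \ref{prop:springer}, this has the form $\sum_ae_a\Psi_a$, where $e_a\in A_Q$ and each $\Psi_a\colon G^2\to\fg$ is equivariant. Put $\Psi=\sum_a\xi(e_a)\Psi_a$. For $g=ulu^{-1}$ as in the statement, $\Psi(g,y)$ is a unit multiple of $\Ad(u)\mu(u^{-1}yu)$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:reductive}$]
Choose topological generators $g_0=\gamma,g_1,\dots,g_m$ of $\Gamma$, with $m\ge1$, and let $\widehat\Gamma\to\Gamma$ be the free profinite group on these symbols. We also write $\rho$ and $\sigma$ for the tuples $(\rho(g_j))$ and $(\sigma(g_j))$.

We will use the fact that submodules of finitely generated $T$-modules are closed. For example, let $V\subset\cO(G)$ be a finitely generated submodule and let $g\in\Gamma$. By continuity, evaluation of $V$ at $\rho(g)$ is a $T$-linear combination of evaluations at words in the $\rho(g_j)^{\pm1}$. So, at each geometric point of $\Spec K$, these words are Zariski dense in $\rho(\Gamma)$. In particular, the tuple $\rho$ is not conjugate into $P^{m+1}$.

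\emph{Step 1: equations for the Selmer group.} Put $\fn=\bigoplus_{\alpha\in\Phi}\fg_\alpha\simeq(\fg/\fp)\otimes S$. Let $M$ be a finitely generated $S$-module, and let $S\oplus M$ be the ring in which $M^2=0$. For $u\in\fn^m\otimes M$, define a continuous homomorphism $\sigma_u\colon\widehat\Gamma\to G(S\oplus M)$ by
\[\sigma_u(g_0)=\sigma(g_0),\qquad\sigma_u(g_j)=(1+u_j)\sigma(g_j)\quad(1\le j\le m).\]
Then $\sigma_u=(1+\kappa_u)\sigma$ for a cocycle $\kappa_u\colon\widehat\Gamma\to\fn\otimes M$, and every continuous cocycle that vanishes on $g_0$ arises from a unique $u$.

For each $v$, let $\xi_v\colon A_{Q_v}\to T$ be evaluation at $\rho(\gamma_v)\in Q_v^\rho(K)$. By Definition \ref{def:greenberg}$(ii)$ and $(iii)$, Lemma \ref{lem:local} applies, and gives a morphism $\Psi_v$. Choose lifts to $\widehat\Gamma$ of the elements of $\Gamma_v$, and consider the equations
\begin{align}
\ell(\sigma_u(w))&=0\qquad\text{for all }w\in\ker(\widehat\Gamma\to\Gamma),\label{eq:global}\\
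\Psi_v(\sigma_u(\gamma_v),\sigma_u(y))&=0\qquad\text{for all }v\text{ and all }y\in\Gamma_v.\label{eq:local}
\end{align}
They hold with $\rho$ or $\sigma$ in place of $\sigma_u$. We claim that their solutions $u$ correspond to $\bigoplus_\alpha\Sel_\alpha(M)$.

The left side of \eqref{eq:global} is $\kappa_u(w)$, so \eqref{eq:global} says that $\kappa_u$ factors through $\Gamma$. Assume this, and fix $v$. Conjugating $\sigma_u$ by $1+z$, with $z\in\fn\otimes M$, changes $\kappa_u$ by a coboundary and does not affect \eqref{eq:local}. Since $\fq_v$ is $Z$-stable, $\fn/(\fn\cap\fq_v)$ is a direct summand of $(\fg\otimes S)/\fq_v$, and $1-\Ad\sigma(\gamma_v)$ is invertible on it. We may therefore replace $\kappa_u$ by a cohomologous cocycle $\kappa$ with $\kappa(\gamma_v)\in(\fn\cap\fq_v)\otimes M$.

For $f\in A_{Q_v}$, the differential of $f$ at $\sigma(\gamma_v)$ is a $Z$-invariant linear form on $\fq_v$, so it vanishes on $\fn\cap\fq_v$. Hence, $f$ takes the value $\xi_v(f)$ on $(1+\kappa(\gamma_v))\sigma(\gamma_v)$. By Lemma \ref{lem:local}, equation \eqref{eq:local} holds at $v$ if and only if $\kappa|_{\Gamma_v}$ is zero modulo $\fq_v$. A coboundary in $(\fn/(\fn\cap\fq_v))\otimes M$ that vanishes on $\gamma_v$ is zero, so this is equivalent to the Selmer condition at $v$. This proves the claim.

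\emph{Step 2: algebraic equations.} The equations above involve profinite words, which we now remove. Let $M_0=(\fn^m)^\vee$, and let $u_0\in\fn^m\otimes M_0$ be the universal element. Consider the $T$-linear map
\[\mathrm{ev}\colon F\mapsto(F(\rho),F(\sigma_{u_0}))\in(\fg\otimes K)\times(\fg\otimes(S\oplus M_0))\]
on equivariant morphisms $F\colon G_T^{m+1}\to\fg_T$. If $\Psi\colon G_T^2\to\fg_T$ is equivariant, then
\[(w,w')\mapsto\big(\Psi(\rho(w),\rho(w')),\ \Psi(\sigma_{u_0}(w),\sigma_{u_0}(w'))\big)\]
is a continuous map from $\widehat\Gamma^2$ to a finitely generated $T$-module. It sends pairs of ordinary words into the image of $\mathrm{ev}$. Since these pairs are dense and submodules are closed, it sends all of $\widehat\Gamma^2$ into that image.

It follows that each of the equations \eqref{eq:global} and \eqref{eq:local} has the form $\partial F(\sigma)u=0$, for an equivariant $F\colon G_T^{m+1}\to\fg_T$ with $F(\rho)=0$ and $F(\sigma)=0$. Here, $\partial F(\sigma)$ maps each $\fg_\alpha^m$ to $\fg_\alpha$, because $Z$ centralises $\sigma$.

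\emph{Step 3: conclusion.} Let $\cA$ be the group algebra over $S$ of the abstract free group on the $g_j$. By Burnside's theorem and Nakayama's lemma, it surjects onto each $\End_S(\fg_\alpha)$. Let $\cR$ be the $\cA$-module generated by the maps $\partial F(\sigma)$ of Step 2. By Step 1, the associated module $N_\alpha$ represents $\Sel_\alpha$.

If $w$ is an ordinary word, then $\Ad(w)F$ is equivariant, vanishes at $\rho$ and $\sigma$, and has derivative $\Ad\sigma(w)\circ\partial F(\sigma)$. Thus, every element of $\cR$ is the derivative of an equivariant morphism that vanishes at $\rho$ and $\sigma$. By Theorem \ref{thm:jacobian}, applied over polynomial rings, the hypothesis of Lemma \ref{lem:criterion} holds. So $(N_\alpha)$ is large.
\end{proof}

\subsection{Cuts in the graph of extensions}

\begin{proof}[Proof of Corollary $\ref{cor:graph}$]
Replacing $T$ by the completion of $T[t]_{(\pi)}$ preserves lengths, so we may assume that $\F$ is infinite. The algebra $R$ is finite over $T$. By the Brauer--Nesbitt theorem, its simple modules are the $\overline\sigma_i$. Lifting idempotents, we find an idempotent $e\in R$ that has rank one on every $\sigma_i$. Then $ReR=R$, so replacing $R$ by $eRe$ does not change the Ext groups. The representation of $eRe$ on $\rho(e)K^n$ is absolutely irreducible. It has dimension $k$, by \eqref{eq:charpoly} for $a=e$, and dividing \eqref{eq:charpoly} by $t^{n-k}$ gives the required congruence. Hence, we may assume that every $\sigma_i$ is a character.

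Since $\F$ is infinite, $R$ is not a finite union of proper $T$-submodules. So there is an element $\gamma\in R$ such that $\sigma_i(\gamma)-\sigma_j(\gamma)$ generates the ideal $(\sigma_i-\sigma_j)(R)$ of $S$, for all $i$ and $j$. An inner derivation that vanishes on $\gamma$ is then zero. Taking $R_{v_0}=T[\gamma]$, we obtain injections
\[\Hom_S(N_{ij},S)=\Sel_{ij}(S)\hookrightarrow\Ext^1_{R/\pi^hR}(\sigma_j,\sigma_i).\]
The module $\Hom_S(N_{ij},S)$ has the same length as $N_{ij}$, and $\Fitt_S(N_{ij})=(\pi^{\len N_{ij}})$. By Theorem \ref{thm:gln}$(i)$ and Lemma \ref{lem:gauss}, the product of these ideals over $i\in A$ and $j\in B$ is zero in $T/\pi^h$. Therefore, the lengths add up to at least $h$.
\end{proof}

\begin{thebibliography}{DKSW23}

\bibitem[ABW82]{ABW} K.~Akin, D.~Buchsbaum and J.~Weyman, \emph{Schur functors and Schur complexes}, Adv. Math. \textbf{44} (1982).

\bibitem[Bel03]{Bel} J.~Bella\"iche, \emph{\`A propos d'un lemme de Ribet}, Rend. Sem. Mat. Univ. Padova \textbf{109} (2003).

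\bibitem[BC09]{BC} J.~Bella\"iche and G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque \textbf{324} (2009).

\bibitem[DKSW23]{DKSW} S.~Dasgupta, M.~Kakde, J.~Silliman and J.~Wang, \emph{The residually indistinguishable case of Ribet's method for $\GL_2$}, arXiv:2310.16396.

\bibitem[Don92]{Don} S.~Donkin, \emph{Invariants of several matrices}, Invent. Math. \textbf{110} (1992).

\bibitem[FS21]{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[HP15]{HP} M.~Heusener and J.~Porti, \emph{Representations of knot groups into $\mathrm{SL}_n(\mathbb C)$ and twisted Alexander polynomials}, Pacific J. Math. \textbf{277} (2015).

\bibitem[Jan03]{Jan} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[Laf18]{Laf} V.~Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. \textbf{31} (2018).

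\bibitem[MW84]{MW} B.~Mazur and A.~Wiles, \emph{Class fields of abelian extensions of $\mathbb Q$}, Invent. Math. \textbf{76} (1984).

\bibitem[OW21]{OW1} A.~Ophir and A.~Weiss, \emph{On Ribet's lemma for $\GL_2$ modulo prime powers}, arXiv:2111.01559.

\bibitem[OW24]{OW2} A.~Ophir and A.~Weiss, \emph{Maximal stable lattices in representations over discretely valued fields}, arXiv preprint (2024).

\bibitem[Rib76]{Rib} K.~Ribet, \emph{A modular construction of unramified $p$-extensions of $\mathbb Q(\mu_p)$}, Invent. Math. \textbf{34} (1976).

\bibitem[SU14]{SU} C.~Skinner and E.~Urban, \emph{The Iwasawa main conjectures for $\GL_2$}, Invent. Math. \textbf{195} (2014).

\bibitem[Ste65]{St65} R.~Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES \textbf{25} (1965).

\bibitem[Ste75]{St75} R.~Steinberg, \emph{On a theorem of Pittie}, Topology \textbf{14} (1975).

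\bibitem[Sud26]{Sud} A.~Sudarshan, \emph{Symplectic extension graphs and Ribet's lemma}, arXiv:2610.19434.

\bibitem[Tot18]{Tot} B.~Totaro, \emph{Hodge theory of classifying stacks}, Duke Math. J. \textbf{167} (2018).

\bibitem[Urb01]{Urb} E.~Urban, \emph{Selmer groups and the Eisenstein--Klingen ideal}, Duke Math. J. \textbf{106} (2001).

\bibitem[VX15]{VX} K.~Vilonen and T.~Xue, \emph{The null-cone and cohomology of vector bundles on flag varieties}, arXiv:1505.07619.

\bibitem[Wie69]{Wie} H.~Wiebe, \emph{\"Uber homologische Invarianten lokaler Ringe}, Math. Ann. \textbf{179} (1969).

\bibitem[Wil90]{Wil} A.~Wiles, \emph{The Iwasawa conjecture for totally real fields}, Ann. of Math. \textbf{131} (1990).

\bibitem[Zhu20]{Zhu} X.~Zhu, \emph{Coherent sheaves on the stack of Langlands parameters}, arXiv:2008.02998.

\end{thebibliography}

\end{document}
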